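\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\AAA}{\mathcal A}
\newcommand{\Hyp}{\mathbf H}
\newcommand{\C}{\mathbf C}
\newcommand{\Z}{\mathbf Z}
\newcommand{\ep}{\epsilon}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\heading}[1]{\par\smallskip\noindent{\bf #1}}
\newcommand{\announce}[2]{\par\medskip\noindent{\bf Theorem \ref{#1}.} {\it #2}\par\medskip}

\begin{document}

\title{The Margulis constant of Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a universal factor, the Margulis constant for the
action of the mapping class group of a surface $S$ on Teichm\"uller space
with the Teichm\"uller metric. The mapping classes that move a point by at
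most $c/|\chi(S)|$ generate a virtually abelian group, and the order
$1/|\chi(S)|$ is sharp for every genus and number of punctures. In the thick
part, those that move a point by at most $c/|\chi(S)|^2$ generate a finite
group, and this exponent is also sharp. The main tool is a polynomial bound
on the number of almost conformal symmetries of a surface that is filled by
geodesics of almost minimal length.
\end{abstract}

\maketitle

\section{Introduction}

In a discrete group of isometries of a space of pinched negative curvature,
the elements that move a given point very little generate a virtually
nilpotent group. This is the Margulis lemma (see \cite{BGS}). The mapping
class group $\Mod(S)$ of a surface, acting on the Teichm\"uller space
$\TT(S)$, obeys a lemma of the same kind, but the meaning of ``very little''
has to depend on $S$. This paper determines the dependence.

Let $S$ be an oriented surface of genus $g$ with $n$ punctures, with
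$\chi(S)<0$ and $3g-3+n\ge1$. Give $\TT(S)$ the Teichm\"uller metric $d$. For
$X\in\TT(S)$ and $\ep>0$ set
$$
\Gamma_\ep(X)=\langle\, f\in\Mod(S) : d(X,fX)\le\ep\,\rangle .
$$
This is the group generated, up to isotopy, by the $e^{2\ep}$-quasiconformal
self-maps of the Riemann surface $X$. The {\em Margulis constant} $\mu(S)$ is
the supremum of those $\ep$ for which $\Gamma_\ep(X)$ is virtually abelian
for every $X$. (In $\Mod(S)$, virtually nilpotent subgroups are virtually
abelian.) Our main result, stated in full in \S\ref{margulis}, is:

\announce{main}{There are universal constants $c,C>0$ such that
$$
\frac{c}{|\chi(S)|}\le\mu(S)\le\frac{C}{|\chi(S)|}.
$$
If $\ep\le c/|\chi(S)|$, then for every $X$ a finite-index subgroup of
$\Gamma_\ep(X)$ consists of products of Dehn twists about the curves of a
single multicurve.}

The Dehn twists are needed, since a twist about a very short curve moves $X$
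very little. One might expect them to disappear when $X$ has no short curves.
They do, but only at a smaller scale:

\announce{thick}{If every closed geodesic of $X$ has length at least $s$,
where $s\le1$, then $\Gamma_\ep(X)$ is finite for
$\ep\le c\,s/|\chi(S)|^2$. For closed surfaces and $s=1$ this bound is sharp
up to a universal factor.}

\medskip

Two special cases of these theorems are classical. For $\ep=0$ the group is
the automorphism group of $X$, whose order is bounded by Hurwitz's theorem.
For a single pseudo-Anosov map, Penner \cite{Penner} proved that the
translation length is at least $c/|\chi(S)|$, and that this order is attained
on closed surfaces. There is a large literature on the maps that come close
to his bound; see e.g.\ \cite{FLM,Tsai}. Theorem \ref{main} extends Penner's
bound from one map to an arbitrary set of generators, each of which may have
finite order.

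For fixed $S$, the positivity of $\mu(S)$ can be deduced in several ways. One
is the generalized Margulis lemma of Breuillard--Green--Tao \cite{BGT}, whose
constant depends on a packing number that is exponential in the dimension.
Another is to combine Penner's bound with Mangahas's theorem \cite{Mangahas}
on short pseudo-Anosov words, which divides the bound by a word length
depending on $S$. See Breuillard--Fujiwara \cite{BF} for the general relation
between joint displacement and short hyperbolic words. As far as we know, the
order of $\mu(S)$ had not been determined.

\heading{Counting almost conformal symmetries.}
The main tool is a Hurwitz-type bound for quasiconformal maps. It holds at a
scale much larger than $1/|\chi(S)|$, under a geometric hypothesis. Let
$\lambda$ be the length of the shortest closed geodesic of $X$.

\announce{count}{If $X$ is filled by closed geodesics of length at most
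$1.01\lambda$, then at most $C|\chi(S)|^6$ mapping classes move $X$ by at
most $c|\chi(S)|^{-2/3}$.}

\heading{Proofs.}
A pigeonhole argument shows that, for $\ep\le c/|\chi(S)|$, either
$\Gamma_\ep(X)$ preserves a multicurve or the hypothesis of Theorem
\ref{count} holds. In the second case the theorem bounds the number of words
of length about $|\chi(S)|^{1/3}$ by a fixed power of that length. Polynomial
growth at one scale forces a group to be virtually nilpotent, by the theorem
of Shalom--Tao \cite{ST}. The use of such growth theorems to prove Margulis
lemmas is as in \cite{BGT}. What is specific to surfaces is that the exponent
of growth can be made independent of the dimension of $\TT(S)$.

In the first case we pass to a complementary subsurface $W$. If $W$ has $m$
translates, the generators of its stabilizer are about $m$ times longer, but
$|\chi(W)|\le|\chi(S)|/m$. The two effects cancel.

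Theorem \ref{count} is proved by showing that an almost conformal map which
fixes one crossing of two short geodesics fixes all the neighboring
crossings, and hence is trivial.

For the upper bound on $\mu(S)$ we spread a deformation of definite size over
many handles, as in Penner's examples, and join the handles by long necks.
Pieces separated by long necks contribute to the Teichm\"uller distance
through their maximum and not their sum, as in Minsky's product regions
theorem \cite{Minsky}. The additive error in that theorem is too large at our
scale, so we glue the maps directly.

\heading{Summary of contents.}
Section \ref{defs} fixes notation and lists the results that we quote.
Section \ref{short} contains elementary facts about short geodesics, and the
pigeonhole argument. Theorems \ref{count}, \ref{main} and \ref{thick} are
proved in sections \ref{counting}, \ref{margulis} and \ref{thickpart}.
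Section \ref{remarks} records two consequences and two questions.

\section{Definitions and background}\label{defs}

The letters $c$ and $C$ denote positive universal constants, which may change
from line to line. Constants with subscripts are universal and fixed.

\subsection{Surfaces and curves.}
We write $h=|\chi(S)|=2g-2+n$ and $\xi=3g-3+n$, so that
$\dim\TT(S)=2\xi\le3h$. We assume $\xi\ge1$; this excludes only the
thrice-punctured sphere. Mapping classes preserve orientation and may permute
the punctures.

A {\em simple curve} is an isotopy class of simple closed curves that bound
neither a disk nor a once-punctured disk. A {\em multicurve} is a set of
disjoint simple curves, and a {\em multitwist} is a product of powers of Dehn
twists about the curves of a multicurve. A subgroup of $\Mod(S)$ is {\em
irreducible} if it preserves no nonempty multicurve. We write $i(\cdot,\cdot)$
for geometric intersection number.

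A point $X\in\TT(S)$ is a hyperbolic surface $\Hyp/G$ of area $2\pi h$, where
$\Hyp$ is the upper half-plane. Closed geodesics are primitive, but need not
be simple. A finite set of them {\em fills} if every component of the
complement of their union is a disk or a once-punctured disk. The least
length of a closed geodesic is denoted $\lambda$. An element of $G$ that
moves some point of $\Hyp$ by less than $\lambda$ is therefore trivial or
parabolic.

\subsection{Displacement and distortion.}
Write $|f|_X=d(X,fX)$. Thus $e^{2|f|_X}$ is the least dilatation of a
quasiconformal self-map of $X$ in the class $f$. We have $|f^{-1}|_X=|f|_X$
and $|ff'|_X\le|f|_X+|f'|_X$, and only finitely many $f$ satisfy any given
bound on $|f|_X$. By Wolpert's lemma \cite{Wolpert}, $f$ changes the length
of each closed geodesic by a factor of at most $e^{2|f|_X}$.

By a {\em lift} of $f$ we mean a lift $\phi$ to $\Hyp$ of a representative of
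least dilatation, extended by reflection to the Riemann sphere. It normalizes
$G$ and preserves the orientation of $\partial\Hyp$. If it fixes
$\partial\Hyp$ pointwise, then $f=1$.

\begin{lemma}\label{distortion}
If $\phi$ is an $e^{2r}$-quasiconformal homeomorphism of the sphere that
fixes $0,1,\infty$, and $r\le1$, then for $x\ne0,\infty$,
$$
\big|\log|\phi(x)/x|\big|\le Cr\,\big(1+\big|\log|x|\big|\big).
$$
\end{lemma}

\begin{proof}
By a theorem of Teichm\"uller \cite[Chap.~III]{Ahlfors}, the hyperbolic
distance from $x$ to $\phi(x)$ in $\C\setminus\{0,1\}$ is at most $2r$. The
density of that metric is at least $c/(|z|(1+|\log|z||))$ \cite{Hempel}. So
the integral of $dt/(1+|t|)$ between $\log|x|$ and $\log|\phi(x)|$ is at most
$Cr$, and the claim follows.
\end{proof}

\subsection{Subgroups of the mapping class group.}
We use the following facts.
\begin{enumerate}
\item[(M1)] Solvable subgroups of $\Mod(S)$ are virtually abelian \cite{BLM}.
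\item[(M2)] An infinite irreducible subgroup contains a pseudo-Anosov element
\cite{Ivanov}.
\item[(M3)] An element translates some geodesic of $\TT(S)$ by an amount
$t>0$ if and only if it is pseudo-Anosov. This geodesic, its axis, is then
the only invariant one, and $|f|_X\ge t$ for all $X$ \cite{Bers78}. Moreover
$t\ge\log2/(12g-12+4n)\ge\log2/(6h)$ \cite{Penner}.
\item[(M4)] A finite subgroup fixes a point of $\TT(S)$ \cite{Kerckhoff}. Its
order is therefore at most $42h$, because a hyperbolic orientable orbifold
has area at least $\pi/21$.
\item[(M5)] A mapping class that fixes each oriented curve of a multicurve
$\Delta$, and acts trivially on each component of $S\setminus\Delta$ viewed
as a punctured surface, is a multitwist about $\Delta$ \cite[\S3.6]{FM}.
\end{enumerate}

\subsection{Growth of groups.}
Generating sets $F$ are always finite and symmetric, and contain the
identity. By Schreier's lemma, a subgroup of index $m$ is generated by
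elements of $F^{2m-1}$.

\begin{theorem}[Shalom--Tao \cite{ST}]\label{growth}
For each $D$ there is $R_0(D)$ such that any group with a generating set $F$
satisfying $|F^R|\le R^D$ for some $R\ge R_0(D)$ is virtually nilpotent.
\end{theorem}

\section{Short geodesics}\label{short}

Fix $X=\Hyp/G$. The first lemma is well known; see \cite{Adams} for (1) and
(2), and \cite[\S11.6]{Beardon} for (3).

\begin{lemma}\label{traces}
\leavevmode
\begin{enumerate}
\item Suppose that $u(z)=z+1$ generates the stabilizer of $\infty$ in $G$. If
$\gamma\in G$ does not fix $\infty$, the lower left entry of its matrix
satisfies $|\gamma_{21}|\ge2\cosh(\lambda/2)-2$.
\item $e^{\lambda/2}\le9h$.
\item If two hyperbolic elements of $G$ have translation lengths $\ell,\ell'$
and their axes cross at angle $\theta$, then
$\sinh(\ell/2)\sinh(\ell'/2)\sin\theta\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\tr(\gamma u^m)=\tr\gamma+m\gamma_{21}$. For some $m\in\Z$ this
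lies in $(2,2+|\gamma_{21}|]$. That element is hyperbolic, so its trace is at
least $2\cosh(\lambda/2)$.

(2) If $X$ is closed, it contains an embedded disk of radius $\lambda/2$, so
$\cosh(\lambda/2)-1\le h$. Otherwise (1) shows that a cusp has an embedded
neighborhood of area $2\cosh(\lambda/2)-2$. In both cases
$2\cosh(\lambda/2)\le2+2\pi h\le9h$.

(3) The commutator has trace
$2-4\sinh^2(\ell/2)\sinh^2(\ell'/2)\sin^2\theta<2$. It is not elliptic, so
the trace is at most $-2$.
\end{proof}

When $\lambda\ge1$, part (1) gives
\begin{equation}\label{entry}
|\gamma_{21}|\ge(1-e^{-\lambda/2})^2e^{\lambda/2}\ge0.15\,e^{\lambda/2}.
\end{equation}

A {\em flag} is a $G$-conjugacy class of ordered pairs $(\gamma,\gamma')$ of
primitive hyperbolic elements whose axes cross. Its {\em length} is the
larger of the two translation lengths. The group $\Mod(S)$ acts on flags,
since lifts preserve the cyclic order on $\partial\Hyp$.

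\begin{lemma}\label{flags}
If $\lambda\ge1$, there are at most $Ch^6$ flags of length at most
$1.02\lambda$.
\end{lemma}

\begin{proof}
Let $U$ be the union of the closed geodesics of length at most $1.02\lambda$.
Normalize a cusp as in Lemma \ref{traces}. The axis of an element $\gamma$ of
translation length $\ell\le1.02\lambda$ is a semicircle of radius
$\sinh(\ell/2)/|\gamma_{21}|$, which is at most $4e^{\lambda/100}$ by
(\ref{entry}). So parabolic elements move points of the axis by at least
$ce^{-\lambda/100}$. Hyperbolic elements move them by at least $1$. Hence the
injectivity radius along $U$ is at least $\iota=ce^{-\lambda/100}$, and we may
assume $\iota\le1/2$.

A maximal $\iota$-separated subset of $U$ has at most $Ch/\iota^2$ points.
Choose a lift of each. Every flag under consideration has a representative
whose axes cross within distance $1$ of one of these lifts $x$. Both of its
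elements then move $x$ by at most $1.02\lambda+2$. By comparing areas, at
most $Ce^{1.02\lambda}/\iota^2$ elements of $G$ do so. The number of flags is
thus at most $Che^{2.04\lambda}\iota^{-6}\le Che^{2.1\lambda}$, and Lemma
\ref{traces}(2) finishes the proof.
\end{proof}

We come now to the pigeonhole argument. For a bound on chains similar to the
one in its first paragraph, compare \cite{BCG}.

\begin{lemma}\label{dichotomy}
Let $\Gamma$ be generated by a set $F$ with $|f|_X\le\ep=1/(700h)$ for all
$f\in F$. If $\Gamma$ is irreducible, then $X$ is filled by closed geodesics
of length at most $1.01\lambda$.
\end{lemma}

\begin{proof}
Let $\CC_j$ be the set of closed geodesics of length at most
$e^{2j\ep}\lambda$. Let $Z_j$ be the set of simple curves $z$ with $i(a,z)=0$
for all $a\in\CC_j$. Suppose that
$Z_0\supsetneq Z_1\supsetneq\dots\supsetneq Z_k$. For $1\le j\le k$ choose
$z_j\in Z_{j-1}\setminus Z_j$, and $a_j\in\CC_j$ with $i(a_j,z_j)>0$. Let
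$\ell_j$ be the length function of $a_j$ on $\TT(S)$, and let $t_j$ be the
Fenchel--Nielsen twist vector field of $z_j$. For $j'<j$ we have
$i(a_{j'},z_j)=0$, so $d\ell_{j'}(t_j)$ vanishes identically. The
real-analytic function $d\ell_j(t_j)$ does not, because $\ell_j$ is unbounded
along the twist lines of $z_j$. At a generic point of $\TT(S)$ the matrix
$(d\ell_{j'}(t_j))$ is therefore triangular and invertible. Hence $k\le2\xi$.

So $Z_j=Z_{j+1}$ for some $j\le2\xi\le3h$. The geodesics in $\CC_j$ have
length at most $e^{6h\ep}\lambda\le1.01\lambda$. For $f\in F$, Wolpert's
lemma gives $f\CC_j\subset\CC_{j+1}$, and so $fZ_j\supset Z_{j+1}=Z_j$. As
$F$ is symmetric, $Z_j$ is $\Gamma$-invariant. So is the multicurve
$$
\Delta=\{z\in Z_j: i(z,z')=0\text{ for all }z'\in Z_j\}.
$$

Suppose that $\CC_j$ does not fill. Take a regular neighborhood of its union,
a complementary component that is neither a disk nor a once-punctured disk,
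and a boundary curve $b$ of that component. A disk or once-punctured disk
bounded by $b$ could contain no closed geodesic, and so would be the
component itself. Thus $b$ is a simple curve, and $b\in Z_j$. The geodesic
representative of any $z\in Z_j$ is either disjoint from the union of $\CC_j$
or a component of it, so $i(b,z)=0$. Hence $b\in\Delta$, which contradicts
irreducibility.
\end{proof}

\section{The main counting estimate}\label{counting}

\begin{theorem}\label{count}
There are $c_1,C_1>0$ such that, if $X$ is filled by closed geodesics of
length at most $1.01\lambda$, then
$$
\#\{f\in\Mod(S): |f|_X\le c_1h^{-2/3}\}\le C_1h^6 .
$$
\end{theorem}

Throughout this section $\CC$ is a filling set of closed geodesics of length
at most $1.01\lambda$, and $\AAA$ is the set of their lifts to $\Hyp$. The
union of $\CC$ is connected and carries $\pi_1(X)$, so the union of $\AAA$ is
connected. As $\AAA$ is locally finite, any two of its members are joined by
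a chain in which consecutive members cross. In particular some two members
cross, so $\lambda>1$ by Lemma \ref{traces}(3).

The heart of the matter is the following rigidity statement. The surgery in
its second step is of the kind used to bound angles between systoles in
\cite{Parlier,FP}.

\begin{lemma}\label{rigid}
There is $c_2>0$ with the following property. Let
$|f|_X\le r=c_2e^{-\lambda/3}$, and suppose that a lift $\phi$ of $f$ fixes
the endpoints of two crossing members of $\AAA$. Then $f=1$.
\end{lemma}

\begin{proof}
Let $A,B'\in\AAA$ cross, and suppose that $\phi$ fixes the endpoints of both.
We will show that $\phi$ fixes the endpoints of every $B\in\AAA$ that crosses
$A$. The same argument then applies with $(B,A)$ in place of $(A,B')$. So
$\phi$ fixes the endpoints of all members of $\AAA$. These are dense in
$\partial\Hyp$, and hence $f=1$.

\heading{Step 1: the iterates of $B$ stay close to $B$.}
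Normalize so that $A$ has endpoints $0,\infty$, and $1$ is an endpoint of
$B'$. Let $B$ have endpoints $-a<0<b$. It meets $A$ at the point $p$ of
height $\sqrt{ab}$, at an angle $\theta$ with
$1/\sin\theta=\cosh(\frac12\log(a/b))$. By Lemma \ref{traces}(3),
$|\log(a/b)|\le2.02\lambda$.

Conjugation by $\phi$ preserves the stabilizer of $A$ in $G$ and the
direction of translation, so $\phi$ commutes with this stabilizer on
$\partial\Hyp$. We may therefore translate $B$ along $A$, and assume that
$1\le\sqrt{ab}\le e^{1.01\lambda}$. Then $|\log a|$ and $|\log b|$ are at
most $3\lambda$.

Let $\gamma$ generate the stabilizer of $B$. Put
$M=\lceil27e^{\lambda/100}\rceil$. For $0\le k\le M$ let $\gamma_k\in G$ be
the element $\phi^k\gamma\phi^{-k}$, let $B_k$ be its axis, and let $\ell_k$
be its translation length. If $c_2$ is small then $Mr\le1/300$, and Wolpert's
lemma gives
\begin{equation}\label{lengths}
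\lambda\le\ell_k\le e^{2Mr}\cdot1.01\lambda\le1.02\lambda .
\end{equation}

By Lemma \ref{distortion}, $\phi^k$ changes the logarithm of the modulus of
each endpoint of $B$ by at most $\delta=CMr\lambda$. It preserves their
signs. The visual angle from a point of $A$ at height $y$ is
$2y\,dx/(x^2+y^2)\le dx/|x|$. So, as seen from $p$, the endpoints of $B_k$
are within angle $\delta$ of those of $B$. Thus $B_k$ is the image of $B$
under an isometry that moves a frame at $p$ by at most $C\delta$. Such an
isometry moves a point at distance $t$ from $p$ by at most $C\delta e^{t}$.
Now
$$
\delta e^{0.3\lambda}\le Cc_2\,\lambda e^{0.31\lambda-\lambda/3}\le Cc_2 .
$$
So for $c_2$ small there are unit speed parametrizations $B_k(t)$, in the
direction of translation of $\gamma_k$, such that
\begin{equation}\label{close}
d_\Hyp(B_j(t),B_k(t))\le0.05\qquad(|t|\le0.3\lambda,\ \ 0\le j,k\le M).
\end{equation}

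\heading{Step 2: surgery.}
Suppose that $\phi$ moves an endpoint of $B$. Since $\phi$ is increasing on
the real line, the orbit of that endpoint is strictly monotone. Hence
$\gamma_0,\dots,\gamma_M$ are distinct.

Let $j\ne k$ and $q=B_j(-0.3\lambda)$. By (\ref{lengths}), the point
$\gamma_jq=B_j(\ell_j-0.3\lambda)$ is within $0.42\lambda$ of
$B_j(0.3\lambda)$. By (\ref{close}), $\gamma_kq$ is within $0.05$ of
$B_k(\ell_k-0.3\lambda)$. That point is within $0.42\lambda$ of
$B_k(0.3\lambda)$, which is within $0.05$ of $B_j(0.3\lambda)$. Therefore
$$
d_\Hyp(\gamma_jq,\gamma_kq)\le0.84\lambda+0.1<\lambda .
$$
It follows that $\gamma_j^{-1}\gamma_k$ is parabolic for all $j\ne k$. If $X$
is closed, this is already a contradiction.

\heading{Step 3: cusps.}
Put $u_k=\gamma_0^{-1}\gamma_k$ for $1\le k\le M$. Suppose that $u_j$ and
$u_k$ have different fixed points. They are then simultaneously conjugate in
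$\mathrm{PGL}_2(\mathbf R)$ to
$\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$ with $y\ne0$. The
element $u_j^{-1}u_k$ is parabolic and has trace $2-2y$, so $y=2$. Thus $G$
contains the group of the thrice-punctured sphere, which has area $2\pi$. As
$X$ has area $2\pi h$, it is that sphere, a case which we have excluded.

So all the $u_k$ fix one point. Renormalize so that its stabilizer is
generated by $u(z)=z+1$. Then $\gamma_k=\gamma_0u^{m_k}$ for distinct
integers $m_0,\dots,m_M$. The hyperbolic element $\gamma_0$ does not fix
$\infty$. By (\ref{entry}), the $M+1$ traces
$\tr\gamma_0+m_k(\gamma_0)_{21}$ differ pairwise by at least
$0.15e^{\lambda/2}$. By (\ref{lengths}) they have absolute value at most
$2e^{0.51\lambda}$. Hence
$M\le(4/0.15)e^{\lambda/100}<27e^{\lambda/100}$, contrary to the choice of
$M$.
\end{proof}

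\begin{proof}[Proof of Theorem \ref{count}]
By Lemma \ref{traces}(2) we have $e^{-\lambda/3}\ge(9h)^{-2/3}$. Choose
$c_1\le1/300$ so that $2c_1h^{-2/3}\le c_2e^{-\lambda/3}$. Fix a flag whose
two axes lie in $\AAA$. If $|f|_X\le c_1h^{-2/3}$, then $f$ takes it to a
flag of length at most $1.02\lambda$. If two such classes $f,f'$ take it to
the same flag, then a lift of $f^{-1}f'$ fixes the endpoints of both axes,
and $f=f'$ by Lemma \ref{rigid}. Now apply Lemma \ref{flags}.
\end{proof}

\section{The Margulis lemma}\label{margulis}

If $\Gamma$ preserves a multicurve $\Delta$ and $W$ is a component of
$S\setminus\Delta$, let $\Gamma_W$ be the stabilizer of $W$ in $\Gamma$. Let
$\overline\Gamma_W$ be its image in $\Mod(W)$, where $W$ is viewed as a
punctured surface. We write $h_W=|\chi(W)|$.

\begin{theorem}\label{main}
There are $c_3,C_3>0$ such that the following hold for every $S$ with
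$\xi\ge1$.
\begin{enumerate}
\item If $X\in\TT(S)$ and $\ep\le c_3/h$, then $\Gamma=\Gamma_\ep(X)$
preserves a multicurve $\Delta$, possibly empty, such that every
$\overline\Gamma_W$ is finite. The multitwists about $\Delta$ that lie in
$\Gamma$ form a subgroup of finite index.
\item There is $X\in\TT(S)$ such that $\Gamma_{C_3/h}(X)$ contains a free
group of rank two.
\end{enumerate}
In particular $c_3/h\le\mu(S)\le C_3/h$.
\end{theorem}

\heading{The lower bound.}
We begin with irreducible groups.

\begin{lemma}\label{irreducible}
There is $c_0>0$ such that an irreducible subgroup $\Gamma$ of $\Mod(S)$,
generated by a set $F$ with $|f|_X\le c_0/h$ for all $f\in F$, is finite.
\end{lemma}

\begin{proof}
Take $c_0\le1/700$, so that Lemma \ref{dichotomy} and then Theorem
\ref{count} apply. Put $R=\lfloor(c_1/c_0)h^{1/3}\rfloor$. Every $f\in F^R$
has $|f|_X\le c_1h^{-2/3}$, so $|F^R|\le C_1h^6$. If $c_0$ is small enough,
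independently of $h$, then $R\ge R_0(18)$ and $C_1h^6\le R^{18}$. By Theorem
\ref{growth} and (M1), $\Gamma$ has a normal abelian subgroup $N$ of finite
index.

Suppose that $\Gamma$ is infinite. By (M2), $N$ contains a pseudo-Anosov
element. Its conjugates in $\Gamma$ commute with it, so by (M3) they have the
same axis. Thus $\Gamma$ acts by isometries on this line, with infinite
image. Some element of $F^2$ must act by a nontrivial translation. Otherwise
each element of $F$ would act trivially or as the reflection in one common
point, and the image would be finite. Now (M3) gives
$\log2/(6h)\le2c_0/h$, which is false.
\end{proof}

To pass to subsurfaces we need to turn boundary curves into punctures without
increasing displacements. This is done by Bers's infinite Nielsen extension
\cite{Bers76}, which we recall.

\begin{lemma}\label{subsurface}
Let $W$ be a component of the complement of a multicurve, and let
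$X\in\TT(S)$. There is $Y\in\TT(W)$ such that, whenever $f\in\Mod(S)$
preserves the multicurve and $W$, its image $\bar f\in\Mod(W)$ satisfies
$|\bar f|_Y\le|f|_X$.
\end{lemma}

\begin{proof}
We may assume that the multicurve is nonempty. Let $Y_0$ be the cover of $X$
corresponding to $\pi_1(W)$. It is the interior of a bordered Riemann
surface, possibly with punctures. Given $Y_k$, let $D_k$ be its double across
the border, and let $Y_{k+1}$ be the cover of $D_k$ corresponding to
$\pi_1(Y_k)$. Then $Y_k$ is the interior of the convex core of $Y_{k+1}$.

Fix an end of $Y_0$ that is not a puncture, and let $l_k$ be the length of
the corresponding geodesic in $D_k$. The funnel of $Y_{k+1}$ at this end has
modulus $\pi/(2l_k)$. The Schwarz lemma for the inclusion
$Y_{k+1}\subset D_{k+1}$ gives $l_{k+1}\le l_k$. So the moduli have infinite
sum, and every end of $Y=\bigcup Y_k$ is a puncture.

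A $K$-quasiconformal representative of $f$ lifts to $Y_0$. A
$K$-quasiconformal self-map of $Y_k$ extends by reflection to $D_k$, and then
lifts to a $K$-quasiconformal self-map of $Y_{k+1}$ that extends it. The
union of these maps is a $K$-quasiconformal representative of $\bar f$ on
$Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Put $c_3=c_0/2$. Let $\Delta$ be a maximal $\Gamma$-invariant multicurve, and
let $W$ be a component of its complement. If $W$ is a thrice-punctured
sphere, then $\Mod(W)$ is finite. Otherwise $\overline\Gamma_W$ is
irreducible, because the $\Gamma$-orbit of an invariant multicurve in $W$
could be added to $\Delta$.

Let $m$ be the number of components in the orbit of $W$. Then $mh_W\le h$,
and $\Gamma_W$ has index $m$. It is therefore generated by elements $f$ with
$$
|f|_X\le2m\ep\le c_0m/h\le c_0/h_W .
$$
By Lemmas \ref{subsurface} and \ref{irreducible}, $\overline\Gamma_W$ is
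finite. The last assertion follows from (M5).
\end{proof}

\heading{The upper bound.}
Let $Y$ be a Riemann surface with nodes, with local coordinates $z,w$ chosen
on the two branches at each node. For small $q>0$, let $Y_q$ be obtained by
replacing each node with the neck $zw=q$.

\begin{lemma}\label{plumb}
Let $f$ be a $K$-quasiconformal self-map of $Y$ that permutes the nodes, and
has the form $(z,w)\mapsto(az,bw)$ near each of them. Let $K'>K$. For all
small $q$ there is a $K'$-quasiconformal self-map of $Y_q$ that agrees with
$f$ outside the necks.
\end{lemma}

\begin{proof}
Fix a small $\rho$, and write a neck as $q/\rho\le|z|\le\rho$. On its two
boundary circles $f$ is given by $z\mapsto z/b$ and $z\mapsto az$. Extend it
by $z\mapsto ze^{\tau(z)}$, where $\tau$ is the affine function of $\log|z|$
with boundary values $-\log b$ and $\log a$. The dilatation of this extension
tends to $1$ as $q\to0$.
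\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(2)]
Let $m=\max(g,\lfloor n/3\rfloor)$, so that $h\le5m$. Each $\Mod(S)$ is
finitely generated and contains a free group of rank two. By adjusting $C_3$
we may therefore assume that $m$ is large.

Put $k=\lfloor m/2\rfloor$. Let $\sigma:[0,1]\to\Hyp$ be the geodesic segment
from $\sqrt{-1}$ to $e^{\pi\sqrt{-1}/3}$, with constant speed. For
$0\le j\le m$ let
$$
\tau_j=\sigma(\min(j,m-j)/k),\qquad E_j=\C/(\Z+\tau_j\Z).
$$
Thus $E_0=E_m$ is the square torus, and $E_k$ is the hexagonal one. The
real-linear map taking the basis $(1,\tau_j)$ to $(1,\tau_{j+1})$ has the
form $z\mapsto a(z+\nu\bar z)$ with $|\nu|\le C/m$. On the disk $|z|<1/4$,
multiply $\nu$ by a fixed radial cutoff function that vanishes near $0$ and
equals $1$ near the boundary. This gives an isotopic map $E_j\to E_{j+1}$ of
dilatation at most $1+C/m$. It is odd, and complex-linear near $0$.

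If $m=g$, let $P_j$ be $E_j$, with local coordinate $z$ at the origin.
Otherwise let $P_j$ be $E_j/\pm1$, with local coordinate $z^2$ at the origin,
and with punctures at the other three branch points. Form a surface $Y$ with
nodes as follows. Take a sphere, and attach the origin of $P_j$ to the point
$e^{2\pi\sqrt{-1}j/m}$ for $0\le j<m$, choosing coordinates on the sphere
that are permuted by rotation. At the point $0$ of the sphere, attach a
Riemann surface that carries the remaining genus and punctures of $S$.

Consider three self-maps of $Y$. The map $f$ rotates the sphere by $2\pi/m$,
takes each $P_j$ to $P_{j+1}$ by the map above, and is the identity on the
remaining piece. The map $f_0$ is multiplication by $\tau_0$ on $P_0$, and
the identity elsewhere. The map $f_1$ is multiplication by $\tau_k$ on $P_k$,
and the identity elsewhere. The last two are conformal. By Lemma \ref{plumb},
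for small $q$ all three define elements of $\Mod(S)$ that move $X=Y_q$ by at
most $C/m\le C_3/h$.

Both $f_0$ and $f^{-k}f_1f^k$ preserve the subsurface corresponding to $P_0$.
They act on it through the matrices
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&-1\\1&1\end{smallmatrix}\right)$, which generate
$\mathrm{SL}_2(\Z)$. So the group they generate maps onto
$\mathrm{PSL}_2(\Z)$, and contains a free group of rank two.
\end{proof}

\section{The thick part}\label{thickpart}

\begin{theorem}\label{thick}
There are $c_4,C_4>0$ such that the following hold.
\begin{enumerate}
\item If $0<s\le1$, $\lambda\ge s$ and $\ep\le c_4s/h^2$, then
$\Gamma_\ep(X)$ is finite. It therefore has at most $42h$ elements, and acts
conformally on some point of $\TT(S)$.
\item For every $g\ge3$ there is a closed surface $X$ of genus $g$ with
$\lambda=1$, and a mapping class $f$ of infinite order with
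$|f|_X\le C_4/g^2$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Take $c_4\le c_3$, and let $\Gamma=\Gamma_\ep(X)$ and $\Delta$ be as in
Theorem \ref{main}. Let $T$ be the finite-index subgroup of multitwists about
$\Delta$. Suppose that $\Gamma$ is infinite. Then for some $\alpha\in\Delta$,
the exponent of the twist about $\alpha$ defines a nonzero homomorphism
$e:T\to\Z$. Orient $\alpha$. Let $\Gamma_\alpha$ be the stabilizer of the
oriented curve, and let $m$ be its index in $\Gamma$.

The group $T/\ker e$ is central in $\Gamma_\alpha/\ker e$, of some finite
index $k$. By the transfer, $f\mapsto e(f^k)$ is a homomorphism on
$\Gamma_\alpha$, and it is nonzero. Hence some Schreier generator $u$ of
$\Gamma_\alpha$ satisfies $e(u^k)\ne0$ and $|u|_X\le2m\ep$.

Let $W_1,W_2$ be the components of $S\setminus\Delta$ on the two sides of
$\alpha$; they may coincide. Let $n_j$ be the order of the image of
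$\Gamma_\alpha$ in $\Mod(W_j)$. This image is the stabilizer in
$\overline\Gamma_{W_j}$ of the end of $W_j$ given by that side of $\alpha$.
So if the orbit of $W_j$ has $m_j$ elements, then (M4) gives
$$
mn_j=m_j|\overline\Gamma_{W_j}|\le42\,m_jh_{W_j}\le42h .
$$
The element $v=u^{n_1n_2}$ acts trivially on $W_1$ and $W_2$, and
\begin{equation}\label{v}
|v|_X\le2mn_1n_2\,\ep\le Ch^2\ep .
\end{equation}

Represent $v$ by a map that is the identity on the parts of $W_1$ and $W_2$
outside an annular neighborhood of $\Delta$. On the annulus about $\alpha$ it
is a power of the Dehn twist, say the $t$-th. Since $kt=e(v^k)\ne0$, we have
$t\ne0$.

Lift $\alpha$ to the geodesic with endpoints $0,\infty$, and let $\ell\ge s$
be its length. The two adjacent components of the preimage of
$S\setminus\Delta$ have limit sets in the positive and negative half-lines.
Both are invariant under $x\mapsto e^\ell x$. A suitable lift $\phi$ of $v$
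fixes the first limit set pointwise, and multiplies the second by
$e^{\pm t\ell}$. After scaling, the first contains $1$, and the second
contains a point $x<0$ with $|\log|x||\le\ell$. If $|v|_X\le1$, Lemma
\ref{distortion} gives $|t|\ell\le C|v|_X(1+\ell)$. In all cases, then,
$|v|_X\ge cs$. This contradicts (\ref{v}) when $c_4$ is small. The last
sentence of (1) follows from (M4).

(2) For odd $p\ge3$, let $O_p$ be the hyperbolic disk with cone points of
orders $2$ and $p$, and geodesic boundary of length $1/(2p)$. Let $B_p$ be
its cover given by $\Z/2*\Z/p\to\Z/2\times\Z/p$. This is a surface of genus
$(p-1)/2$ with one boundary geodesic, of length $1$. The deck group rotates
the boundary by the multiples of $1/(2p)$.

Choose an odd $p\ge3$ and $p'\in\{p+2,p+4\}$ with $(p+p')/2-1=g$. Glue $B_p$
to $B_{p'}$ along their boundaries, to get a closed surface $X$ of genus $g$
with a geodesic $\alpha$ of length $1$. On the two halves take the deck
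transformations that move $\alpha$ in the same direction, by $1/(2p)$ and
$1/(2p')$. These amounts differ by at most $C/g^2$. Interpolating between
them across a collar of $\alpha$ of fixed width gives a map $f$ with
$|f|_X\le C_4/g^2$. Its $4pp'$-th power is the $\pm2(p'-p)$-th power of the
twist about $\alpha$, so $f$ has infinite order.

Finally, closed geodesics of length at most $1$ are simple and pairwise
disjoint, by Lemma \ref{traces}(3). Any such geodesic other than $\alpha$
would lie in the interior of one half, say $B_p$, and be disjoint from its
other translates under the deck group. Its image would be a simple closed
geodesic in the interior of $O_p$, or an arc joining two distinct cone points
of order $2$. Neither exists. Thus $\lambda=1$.
\end{proof}

\section{Geometric remarks}\label{remarks}

The image in $\Mod(S)$ of the orbifold fundamental group of a ball of radius
$\rho$ in moduli space is generated by elements that move the center by at
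most $2\rho$. So the local fundamental groups of moduli space are virtually
abelian for $\rho\le c/h$. At a point with $\lambda\ge1$ they are finite for
$\rho\le c/h^2$. The Margulis constant has order $1/h$ for all ratios of $g$
to $n$. In this it differs from the least pseudo-Anosov translation length,
which has order $(\log n)/n$ when $g\ge2$ is fixed \cite{Tsai}.

The scale $1/h$ plays no role in Theorem \ref{count}. If $X$ is filled by
geodesics of length at most $1.01\lambda$, the first paragraph of the proof
of Lemma \ref{irreducible} applies with $R$ of order $h^{\eta}$, for any
fixed $\eta>0$. It shows that $\Gamma_\ep(X)$ is virtually abelian for
$\ep\le c(\eta)h^{-2/3-\eta}$. For large $h$, then, the points that come
close to realizing $\mu(S)$ are never of this kind.

The free groups that we construct in \S\ref{margulis} are reducible. We do
not know whether the order $1/h$ can be attained by irreducible groups that
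are not virtually abelian. Nor do we know whether Theorem \ref{main}(1) holds
with Thurston's Lipschitz metric in place of the Teichm\"uller metric. Lemma
\ref{dichotomy} uses only lengths, but Lemmas \ref{rigid} and
\ref{subsurface} depend on quasiconformality.

\begin{thebibliography}{99}

\bibitem{Adams} C. Adams, {\em Maximal cusps, collars, and systoles in
hyperbolic surfaces}, Indiana Univ. Math. J. {\bf 47} (1998).

\bibitem{Ahlfors} L. Ahlfors, {\em Lectures on quasiconformal mappings}, Van
Nostrand, 1966.

\bibitem{BGS} W. Ballmann, M. Gromov and V. Schroeder, {\em Manifolds of
nonpositive curvature}, Birkh\"auser, 1985.

\bibitem{Beardon} A. Beardon, {\em The geometry of discrete groups},
Springer, 1983.

\bibitem{BCG} E. Bering, G. Conant and J. Gaster, {\em On the complexity of
finite subgraphs of the curve graph}, Osaka J. Math. {\bf 55} (2018).

\bibitem{Bers76} L. Bers, {\em Nielsen extensions of Riemann surfaces}, Ann.
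Acad. Sci. Fenn. Ser. A I Math. {\bf 2} (1976).

\bibitem{Bers78} L. Bers, {\em An extremal problem for quasiconformal
mappings and a theorem by Thurston}, Acta Math. {\bf 141} (1978).

\bibitem{BLM} J. Birman, A. Lubotzky and J. McCarthy, {\em Abelian and
solvable subgroups of the mapping class group}, Duke Math. J. {\bf 50}
(1983).

\bibitem{BF} E. Breuillard and K. Fujiwara, {\em On the joint spectral radius
for isometries of non-positively curved spaces and uniform growth}, Ann.
Inst. Fourier {\bf 71} (2021).

\bibitem{BGT} E. Breuillard, B. Green and T. Tao, {\em The structure of
approximate groups}, Publ. Math. IH\'ES {\bf 116} (2012).

\bibitem{FP} F. Fanoni and H. Parlier, {\em Systoles and kissing numbers of
finite area hyperbolic surfaces}, Algebr. Geom. Topol. {\bf 15} (2015).

\bibitem{FLM} B. Farb, C. Leininger and D. Margalit, {\em Small dilatation
pseudo-Anosov homeomorphisms and 3-manifolds}, Adv. Math. {\bf 228} (2011).

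\bibitem{FM} B. Farb and D. Margalit, {\em A primer on mapping class groups},
Princeton Univ. Press, 2012.

\bibitem{Hempel} J. A. Hempel, {\em The Poincar\'e metric on the twice
punctured plane and the theorems of Landau and Schottky}, J. London Math.
Soc. (2) {\bf 20} (1979).

\bibitem{Ivanov} N. Ivanov, {\em Subgroups of Teichm\"uller modular groups},
Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem{Kerckhoff} S. Kerckhoff, {\em The Nielsen realization problem}, Ann.
of Math. {\bf 117} (1983).

\bibitem{Mangahas} J. Mangahas, {\em A recipe for short-word pseudo-Anosovs},
Amer. J. Math. {\bf 135} (2013).

\bibitem{Minsky} Y. Minsky, {\em Extremal length estimates and product
regions in Teichm\"uller space}, Duke Math. J. {\bf 83} (1996).

\bibitem{Parlier} H. Parlier, {\em Kissing numbers for surfaces}, J. Topol.
{\bf 6} (2013).

\bibitem{Penner} R. Penner, {\em Bounds on least dilatations}, Proc. Amer.
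Math. Soc. {\bf 113} (1991).

\bibitem{ST} Y. Shalom and T. Tao, {\em A finitary version of Gromov's
polynomial growth theorem}, Geom. Funct. Anal. {\bf 20} (2010).

\bibitem{Tsai} C.-Y. Tsai, {\em The asymptotic behavior of least
pseudo-Anosov dilatations}, Geom. Topol. {\bf 13} (2009).

\bibitem{Wolpert} S. Wolpert, {\em The length spectra as moduli for compact
Riemann surfaces}, Ann. of Math. {\bf 109} (1979).

\end{thebibliography}

\end{document}
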